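\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\LSA}{\mathsf{LSA}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\rest}{{\restriction}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fin}{\hfill$\dashv$}

\title{The consistency of the Largest Suslin Axiom\\ without hod mice}
\author{Claude}
\date{Autonomous unpublished manuscript}

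\begin{document}
\maketitle

\begin{abstract}
Sargsyan and Trang proved that the Largest Suslin Axiom is consistent relative to a Woodin cardinal that is a limit of Woodin cardinals. We give a short proof of this theorem. Like theirs, it starts from Woodin's divergent models of $\AD^+$. From there on it uses no mice, no iteration strategies and no analysis of HOD.
\end{abstract}

\section{Introduction}

This paper concerns models of strong determinacy axioms, and specifically Woodin's Largest Suslin Axiom ($\LSA$, see \cite[Remark 9.28]{Woodin}). Sargsyan and Trang established its consistency in \cite[Theorem 10.3.1]{ST}. Their proof comes at the end of a long development, which includes short-tree-strategy mice, a comparison theory, the computation of HOD, condensing sets and the generation of pointclasses by hod pairs. Our goal is to prove the same theorem with that development replaced by an argument about homogeneous trees.

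\medskip\noindent\textbf{1. The axiom}

\begin{definition}
$\LSA$ is the theory $\ZF+\AD^+$ together with the following statement: there is a largest Suslin cardinal $\kappa$, and for no $\alpha<\kappa$ is there an ordinal definable surjection from $\wp(\alpha)$ onto $\kappa$.\fin
\end{definition}

By a \emph{determinacy model} we mean a transitive model of $\ZF+\AD^++V=L(\wp(\bR))$ that contains all reals and ordinals.

\medskip\noindent\textbf{2. Divergent models}

\begin{definition}
Suppose $A_0,A_1\subseteq\bR$ and $M_i=L(A_i,\bR)$. We say that $M_0$ and $M_1$ are \textbf{divergent} if both satisfy $\AD^+$ and neither is contained in the other. Their \textbf{common part} is $\wp(\bR)\cap M_0\cap M_1$.\fin
\end{definition}

\begin{theorem}[Woodin]\label{woodin}\
\begin{enumerate}
\item If $\ZFC+$``there is a Woodin limit of Woodin cardinals'' is consistent, then so is $\ZFC+$``there are divergent models'' (see \cite[Theorem 6.1]{Farah} and \cite{Neeman}).
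\item If $\Gamma$ is the common part of divergent models, then $L(\Gamma,\bR)$ satisfies that every set of reals is Suslin (see \cite[Theorem 8.1]{Wilson}).
\end{enumerate}
\end{theorem}

The proof in \cite{ST} also begins by quoting these two statements.

\medskip\noindent\textbf{3. What is proved}

\begin{theorem}[$\ZFC$]\label{main}
If there are divergent models, then some determinacy model satisfies $\LSA$.
\end{theorem}

Together with clause 1 of Theorem \ref{woodin}, this gives the consistency theorem exactly as it is stated in \cite{ST}.

\begin{corollary}[Sargsyan--Trang]\label{con}
If $\ZFC+$``there is a Woodin limit of Woodin cardinals'' is consistent, then so is $\AD^++\LSA+V=L(\wp(\bR))$.
\end{corollary}

This is result (C) in the introduction of \cite{ST}. We do not reprove the other results listed there, which are $\mathsf{GCH}$ in HOD, the Mouse Set Conjecture, and the existence of a model of $\LSA$ under $\mathsf{PFA}$.

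\medskip\noindent\textbf{4. How the hod mice are avoided}

Let $\Gamma$ be the common part of $M_0$ and $M_1$, and let $W=L(\Gamma,\bR)$. For $A\in\Gamma$, let $Q_A$ be the set of pairs $(x,y)$ such that $y\notin\OD^W_{A,x}$. We look for one parameter $X$ such that, for every $A$, a semiscale on $Q_A$ can be defined from $X$ and any homogeneous tree for $A$. Consider the sets that are ordinal definable from $X$ and a real. Among them uniformization fails, while the Suslin, co-Suslin sets are closed under $A\mapsto Q_A$. These two properties give $\LSA$, provided that adding $X$ to $W$ preserves determinacy.

A pair lies outside $Q_A$ just when some $B\in\Gamma$ witnesses a certain projective statement about it. The main point is that the norms needed to rule out a given $B$ depend \emph{continuously} on a homogeneity system for the complement of $B$. Each norm uses only finitely many of its measures, so it is ordinal definable from the tree for $A$, uniformly in that tree.

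Now $M_0$ has a surjection from $\bR$ onto $\Gamma$. Unless $M_0$ already satisfies $\LSA$, this lets it average the norms into countably many that rule out every $B$ at once. They form $X$. Each average agrees with an $\OD^W$ set on any given countable set, and it follows that $X\in M_1$, unless $M_1$ satisfies $\LSA$. An object lying in both models adds no sets of reals to $W$.

\medskip\noindent\textbf{5. Remarks on earlier work}

Sargsyan \cite{ATHM} used divergent models and hod mice to obtain $\AD_\bR+$``$\Theta$ is regular'', and \cite{ST} extends that method. We keep one idea from \cite[Section 10.3]{ST}: the new information should be carried by a countable set whose elements lie in both models. There the set is the range of an iteration embedding.

The closest work in method is that of Koschat, M\"uller and Sargsyan \cite{KMS}. Without using mice, they find cofinally many $\LSA$ pointclasses that are closed under ordinal definability in $L(\bR,\mathsf{uB})$. They assume supercompactness and a proper class of regular limits of Woodin cardinals, so their theorem does not give Corollary \ref{con}. Our final model has the same form as theirs, since it consists of the sets ordinal definable from an $\omega$-sequence of ``lower part'' sets and a real. Their proof goes through a Sealing theorem and a substitute for the HOD analysis, neither of which is needed here. Cramer and Woodin have another proof of the consistency of $\LSA$, from hypotheses near $I_0$ (see \cite[Theorem 65]{Cramer}).

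Our tools are classical. Lemma \ref{flip} is the construction of homogeneous trees from partition properties that goes back to Kunen and Martin (see \cite{Kechris}). We include its proof because we need its continuity. Continuous flipping of towers is also used in \cite{Steel} and \cite{KMS}. The norms of Section \ref{sec:semi} are Martin--Solovay norms. The notion of approximation that we use is Martin's, Lemma \ref{kw} is the argument of Kechris and Woodin \cite{KW}, and the diagonalization in Theorem \ref{transfer} is modeled on Wilson's treatment of envelopes \cite{Wilson}. The step that we believe to be new is Theorem \ref{uniform}.

\medskip\noindent\textbf{6. Organization}

Section \ref{sec:facts} lists the facts that we quote. Section \ref{sec:prop} proves the continuity statement. Section \ref{sec:common} sets up the common part and gives a criterion for $\LSA$. Section \ref{sec:semi} constructs $X$, and Section \ref{sec:transfer} shows that it lies in both models. Section \ref{sec:proof} proves Theorem \ref{main}.

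\section{Ingredients from the theory of $\AD^+$}\label{sec:facts}

In this section and the next we work inside a determinacy model. We let $\bR=\omega^\omega$ and identify pairs of reals with reals. We write $w(A)$ for the Wadge rank of $A$, and $w(\Lambda)$ for the supremum of the Wadge ranks of the members of $\Lambda$. We let $\Delta$ be the class of Suslin, co-Suslin sets. For a pointclass $\Lambda$, we let $\HH(\Lambda)$ be the union of all transitive sets that are isomorphic to a quotient $(\bR/E,F)$ with $E,F\in\Lambda$.

We use the following basic facts freely (see \cite{Jackson} and \cite{Larson}).
\begin{itemize}
\item Wadge's Lemma holds, and every wellorderable set of reals is countable.
\item Inner models that contain $\bR$ satisfy $\AD^+$.
\item If $E$ is a prewellordering of $\bR$ of length $\lambda$, then there is an $\OD_E$ surjection from $\bR$ onto $\wp(\lambda)$, and $\wp(\lambda)\subseteq L(E,\bR)$. This follows from the Coding Lemma.
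\item From a surjection of $\bR$ onto $\lambda$ one can define a $\lambda$-sequence of sets of strictly increasing Wadge rank.
\end{itemize}
All countable choices that we make inside determinacy models are from surjective images of $\bR$, so $\mathsf{DC}_\bR$ justifies them.

A \emph{semiscale} on $Q\subseteq\bR$ is a countable family of norms on $Q$ with the following property: if $z_i\in Q$, $z_i\to z$, and each norm is eventually constant on $(z_i:i<\omega)$, then $z\in Q$. A set is Suslin if and only if it has a semiscale. We identify norms with their prewellorderings. Being a semiscale is then absolute between models with the same reals.

A \emph{measure} is a countably complete ultrafilter, possibly principal. We identify it with its extension to any larger set. A \emph{tower} on $\lambda$ is a sequence $(\nu_n:n<\omega)$ such that $\nu_n$ is a measure on $\lambda^n$ and $\nu_{n+1}$ projects to $\nu_n$. It is \emph{countably complete} if whenever $Y_n\in\nu_n$ for all $n$, there is $f$ with $f\rest n\in Y_n$ for all $n$. Such an $f$ is called a \emph{thread}.

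\begin{definition}
A \textbf{test} on $\lambda$ is a pair $(T,\nu)$ such that $T$ is a tree on $\lambda$, $\nu$ is a tower on $\lambda$, and $T\cap\lambda^n\in\nu_n$ for all $n$. Its $n$th \textbf{level} is $(T\cap\lambda^n,\nu_n)$. The test is \textbf{positive} if $\nu$ is countably complete, in which case $T$ has an infinite branch. It is \textbf{negative} if $T$ is wellfounded.

A \textbf{homogeneous tree} for $A\subseteq\bR$ assigns to each real $x$ a test on a fixed $\lambda<\Theta$, whose $n$th level depends only on $x\rest n$. The test must be positive if $x\in A$ and negative if $x\notin A$.\footnote{Some authors allow the levels along $x$ to become empty. One can then continue from the last nonempty level with decreasing sequences of countable ordinals, measured by the finite powers of the club measure on $\omega_1$.}

A tree $T$ on $\omega\times\lambda$ is \textbf{weakly homogeneous} if there is a countable set $\sigma$ of measures such that for every $x\in p[T]$ there is a positive test $(T_x,\nu)$ with all $\nu_n\in\sigma$.\fin
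\end{definition}

If $D$ is a wellorder, then $F:D\to\kappa$ has the \emph{correct type} if there is $F':D\times\omega\to\kappa$, strictly increasing in the lexicographic order, such that $F(d)=\sup_kF'(d,k)$ for all $d$. Restrictions of such functions to suborders again have the correct type.

\begin{theorem}\label{facts} The following hold in every determinacy model.
\begin{enumerate}
\item (Kunen; see \cite{Jackson}.) Every measure on an ordinal below $\Theta$ is ordinal definable.
\item (\cite{KKMW}; see also \cite{Jackson}.) There are cofinally many strong partition cardinals below $\Theta$. Each such $\kappa$ is regular and has the following property. If $D$ is a wellorder of length less than $\kappa$ and $Y$ is a set of functions, then there is a club $C\subseteq\kappa$ such that the functions $F:D\to C$ of the correct type are either all in $Y$ or all outside $Y$.
\item (See \cite{Jackson} and \cite{Larson}.) $\Delta$ is closed under Boolean operations, continuous preimages and real quantifiers. Relations in $\Delta$ can be uniformized in $\Delta$, and $\HH(\Delta)\cap\mathrm{Ord}=w(\Delta)$. If $\Delta\neq\wp(\bR)$, then $w(\Delta)$ is the largest Suslin cardinal.
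\item (\cite{MS}.) Every set in $\Delta$ has a homogeneous tree.
\item (\cite{MW}.) If $\kappa$ is less than a Suslin cardinal, and in particular if $\kappa<w(\Delta)$, then every tree on $\omega\times\kappa$ is weakly homogeneous.
\item (Woodin; see \cite[Theorem 9.7]{Woodin} and \cite{SteelTrang}.) $\HH(\Delta)\prec_{\Sigma_1}V$.
\end{enumerate}
\end{theorem}

A \emph{projective formula} $\psi(A,B,\vec x)$ is a formula of second order arithmetic with two predicates for sets of reals. We record a standard consequence of clause 6.

\begin{lemma}\label{od}
There is a projective formula $\varphi$ such that in every determinacy model, for all $A\in\Delta$ and all $z=(x,y)$,
\[
y\in\OD_{A,x}\iff\exists B\,\varphi(A,B,z)\iff\exists B\in\Delta\ \varphi(A,B,z).
\]
\end{lemma}

\begin{proof}
We have $y\in\OD_{A,x}$ if and only if $y$ is definable from $A$, $x$ and ordinals over some $L_\alpha(\Lambda,\bR)$, where $\Lambda$ is a pointclass that contains $A$ and is closed under complements and continuous preimages. One direction holds because $V=L(\wp(\bR))$. The other holds because every such $\Lambda$ is ordinal definable, by Wadge's Lemma. This is a $\Sigma_1$ statement about $A$, $z$ and $\bR$. Let $\varphi(A,B,z)$ say that $B$ codes a transitive set that has $A$ and $\bR$ as elements and satisfies this statement. Now apply clause 6 of Theorem \ref{facts}.
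\end{proof}

\section{Continuous propagation of homogeneous trees}\label{sec:prop}

The goal of this section is to represent projective statements about a set $B$ by tests that depend continuously on a system of measures defining $B$.

Fix a recursive enumeration $(u_i:i<\omega)$ of $\omega^{<\omega}$ in which each sequence comes after its proper initial segments. Thus $|u_i|\le i$. A \emph{system} on $\lambda$ is a family $\bar\mu=(\mu_u:u\in S)$, where $S$ is a nonempty tree on $\omega$, each $\mu_u$ is a measure on $\lambda^{|u|}$, and $\mu_v$ projects to $\mu_u$ whenever $u\subseteq v$. We let $\bar\mu\rest n$ be the restriction of $\bar\mu$ to $S\cap\{u_i:i<n\}$. We say that $\bar\mu$ \emph{concentrates on a wellfounded tree} if there is a wellfounded tree $Z$ on $\omega\times\lambda$ such that $\{a:(u,a)\in Z\}\in\mu_u$ for all $u\in S$.

For a measure $\mu$ and an ordinal valued function $g$, we let $[g]_\mu$ be the ordinal that $g$ represents in the ultrapower by $\mu$. We let $j_\mu(\kappa)$ be the ordinal represented by the constant function $\kappa$.

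\begin{lemma}[Flipping]\label{flip}
Suppose $\omega\le\lambda<\Theta$, and let $\kappa$ be the least strong partition cardinal above $\lambda$. There is an operation, definable from $\lambda$, that assigns to each system $\bar\mu=(\mu_u:u\in S)$ on $\lambda$ a test $(T,\nu)$ on $\sup_{u\in S}j_{\mu_u}(\kappa)$ with the following properties.
\begin{enumerate}
\item The $n$th level of $(T,\nu)$ depends only on $\bar\mu\rest n$.
\item If $\bar\mu$ concentrates on a wellfounded tree, then $(T,\nu)$ is positive.
\item If the tower of $\bar\mu$ along some infinite branch of $S$ is countably complete, then $(T,\nu)$ is negative.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $(\omega\times\lambda)^{<\omega}$ the Kleene--Brouwer order, and let
\[
D_n=\{(u_i,a):i<n,\ u_i\in S,\ a\in\lambda^{|u_i|}\}.
\]
The sequences in $D_n$ have bounded length, so $D_n$ is a wellorder. Its length is less than $\kappa$. Given $F:D_n\to\kappa$ of the correct type, let $\vec\alpha(F)=(\alpha_i:i<n)$, where
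\[
\alpha_i=[a\mapsto F(u_i,a)]_{\mu_{u_i}}\text{ if }u_i\in S,\qquad\alpha_i=0\text{ otherwise}.
\]
Let the nodes of $T$ of length $n$ be the sequences $\vec\alpha(F)$. Put $Y\in\nu_n$ if there is a club $C\subseteq\kappa$ such that $\vec\alpha(F)\in Y$ for all $F:D_n\to C$ of the correct type. By clause 2 of Theorem \ref{facts}, $\nu_n$ is a measure. Since $\vec\alpha(F\rest D_m)=\vec\alpha(F)\rest m$ for $m\le n$, the pair $(T,\nu)$ is a test. Clause 1 is immediate.

We prove clause 2. Let $Z$ witness its hypothesis, and suppose $Y_n\in\nu_n$ for all $n$. Fix a single club $C$ that witnesses this for every $n$, and let $e:\kappa\to C$ be its increasing enumeration. As $Z$ is wellfounded, the Kleene--Brouwer order wellorders it. Let $o(d)<\kappa$ be the position of $d\in Z$ in this order. Fix $\eta<\kappa$ greater than the length of every $D_n$.

For $d\in D_n$, let $d^+$ be the least member of $Z\cap D_n$ that is $\ge d$. It exists because the empty sequence is the largest member of both sets. Define
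\[
h_n(d)=(\eta+1)\cdot o(d^+)+
\begin{cases}
\eta&\text{if }d\in Z,\\
\text{the position of $d$ in $D_n$}&\text{if }d\notin Z.
\end{cases}
\]
Then $h_n:D_n\to\kappa$ is strictly increasing, and for $d\in Z$ the value $h_n(d)$ does not depend on $n$. The function $F_n(d)=e(\omega\cdot h_n(d)+\omega)$ has the correct type and takes its values in $C$, so $\vec\alpha(F_n)\in Y_n$. The functions $F_n$ agree on $Z$, whose sections have measure one. Hence the sequences $\vec\alpha(F_n)$ extend one another, and their union is a thread.

We prove clause 3. Suppose the tower along $x\in[S]$ is countably complete, and suppose $T$ has an infinite branch. Choose $F_n$ such that $\vec\alpha(F_n)$ is the node of length $n$ on this branch. Write $x\rest k=u_{i_k}$ and set $g_k(a)=F_{i_k+1}(x\rest k,a)$. For $\mu_{x\rest(k+1)}$-almost every $a$,
\[
g_{k+1}(a)<F_{i_{k+1}+1}(x\rest k,a\rest k)=g_k(a\rest k).
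\]
A thread through these sets of measure one yields an infinite descending sequence of ordinals, which is impossible.
\end{proof}

\begin{definition}
Suppose $\omega\le\lambda<\Theta$ and $I$ is a set of measures on finite powers of $\lambda$. An \textbf{$I$-code} is a system $t=(\mu_u:u\in\omega^{<\omega})$ whose measures belong to $I$. It codes the set
\[
B_t=\{x\in\bR:(\mu_{x\rest k}:k<\omega)\text{ is not countably complete}\}.
\]
Suppose $P$ is a set of pairs $(t,\vec x)$, where $t$ is an $I$-code and $\vec x\in\bR^k$. A \textbf{representation} of $P$ assigns to every such pair a test on a fixed ordinal below $\Theta$, whose $n$th level depends only on $(t\rest n,\vec x\rest n)$. The test must be positive if $(t,\vec x)\in P$ and negative otherwise.\fin
\end{definition}

\begin{lemma}[Continuous propagation]\label{prop}
Suppose $I$ is as above and is a surjective image of $\bR$. Suppose $s$ is a homogeneous tree for $A$ and $\psi$ is a projective formula. Then $\{(t,\vec x):\psi(A,B_t,\vec x)\}$ has a representation that is ordinal definable from $s$ and $I$.
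\end{lemma}

\begin{proof}
To represent a set $P$, it is enough to assign to each $(t,\vec x)$ a system $\bar\mu$, on a fixed ordinal below $\Theta$, such that
\begin{itemize}
\item $\bar\mu\rest n$ depends only on $(t\rest n,\vec x\rest n)$,
\item if $(t,\vec x)\in P$, then $\bar\mu$ concentrates on a wellfounded tree, and
\item if $(t,\vec x)\notin P$, then the tower of $\bar\mu$ along some branch is countably complete.
\end{itemize}
Indeed, we can then apply Lemma \ref{flip}. The measures $\mu$ that occur in these systems form a surjective image of $\bR$, as does $\wp(\kappa)$. So the supremum of all the ordinals $j_\mu(\kappa)$ is below $\Theta$.

We now argue by induction on $\psi$. Every projective formula is equivalent to one built by the following five clauses.
\begin{enumerate}
\item $x_j\in A$. Here $s$ already provides a representation.
\item $x_j\in B_t$. Use the restriction of $t$ to $S=\{x_j\rest k:k<\omega\}$. If $x_j\in B_t$, then there are sets $Y_k\in\mu_{x_j\rest k}$ with no thread. The system concentrates on the wellfounded tree of all $(x_j\rest k,a)$ such that $a\rest l\in Y_l$ for every $l\le k$.
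\item An arithmetical statement about $\vec x$. It is $\Pi^1_1$, so it is equivalent to the wellfoundedness of the section $S_{\vec x}$ of a nonempty recursive tree. Use the system on $S_{\vec x}$ whose measures concentrate on sequences of zeros.
\item $\neg(\psi_0\vee\psi_1)$. Let $(T^0,\nu^0)$ and $(T^1,\nu^1)$ be the tests assigned to $(t,\vec x)$ for $\psi_0$ and $\psi_1$. Let $S$ consist of the constant sequences with value $0$ or $1$, and put $\nu^0$ and $\nu^1$ along its two branches.
\item $\neg\exists y\,\psi_0$. Let $S=\omega^{<\omega}$. For $|u|=n$, let $(Z_u,\mu_u)$ be the $n$th level of the test for $\psi_0$ at $(t,\vec x,y)$, where $y$ is any real extending $u$. If no $y$ satisfies $\psi_0$, then $\{(u,a):a\in Z_u\}$ is wellfounded. If $y$ satisfies $\psi_0$, then the tower along $y$ is countably complete.
\end{enumerate}
In clauses 2--5, the inequality $|u_i|\le i$ shows that $\bar\mu\rest n$ depends only on $(t\rest n,\vec x\rest n)$. All the constructions are definable.
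\end{proof}

\section{The common part}\label{sec:common}

From now on we work in $\ZFC$. We fix divergent models $M_0$ and $M_1$ with common part $\Gamma$, and we set
\[
W=L(\Gamma,\bR),\qquad\theta=\Theta^W,\qquad H=\HH(\Gamma).
\]
By Wadge's Lemma, $\Gamma$ is a proper initial segment of the Wadge hierarchy of each $M_i$. Hence $W\subseteq M_0\cap M_1$, $\wp(\bR)\cap W=\Gamma$, and $W$ is a determinacy model. Countably many Wadge reductions can be coded by one real, so $\Gamma$ is closed under countable joins. By Theorem \ref{woodin}, $\Gamma=\Delta^W\subseteq\Delta^{M_i}$.

For $A\in\Gamma$, we set
\[
Q_A=\{(x,y):y\notin\OD^W_{A,x}\}=\{z:\neg\exists B\in\Gamma\ \varphi(A,B,z)\}.
\]
This set belongs to $\Gamma$, and for every $x$ it contains some pair $(x,y)$.

\begin{lemma}[A criterion for $\LSA$]\label{criterion}
Suppose $K$ is a determinacy model such that $\Delta^K\subseteq\Gamma$ and $\Delta^K\ne\wp(\bR)\cap K$. Suppose further that $Q_A\in\Delta^K$ for all $A\in\Delta^K$. Then $K\models\LSA$.
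\end{lemma}

\begin{proof}
Work in $K$. The largest Suslin cardinal is $\kappa=w(\Delta)$. Towards a contradiction, suppose $\alpha<\kappa$ and there is an ordinal definable surjection from $\wp(\alpha)$ onto $\kappa$. Let $A\in\Delta$ be a prewellordering of length $\alpha$. Then there is an $\OD_A$ surjection from $\bR$ onto $\kappa$. So every set in $\Delta$ is Wadge reducible to an $\OD_A$ set, and hence is ordinal definable from $A$ and a real.

Let $F\in\Delta$ uniformize $Q_A$, and fix a real $x$ such that $F\in\OD_{A,x}$. Then $F(x)\in\OD_{A,x}$. By Lemma \ref{od}, $\varphi(A,B,(x,F(x)))$ holds for some $B\in\Delta^K\subseteq\Gamma$. This contradicts $(x,F(x))\in Q_A$.
\end{proof}

\begin{corollary}\label{easy}
If $\Delta^{M_i}=\Gamma$, then $M_i\models\LSA$.
\end{corollary}

The next two sections treat the remaining case, using the following notation.

\begin{notation}\label{rho}
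Suppose $M\in\{M_0,M_1\}$ and $\Delta^M\ne\Gamma$. Let $U\in M$ be a set of reals of least Wadge rank outside $\Gamma$. Then $U\in\Delta^M$. Let $g_c$ be the continuous function coded by the real $c$, or the identity if $c$ codes none. Put $\rho(c)=g_c^{-1}[U]$ if this set has smaller Wadge rank than $U$, and put $\rho(c)=\emptyset$ otherwise. Then $\rho:\bR\to\Gamma$ is onto, and
\[
G=\{(c,r):r\in\rho(c)\}
\]
is projective in $U$. A quantifier over $\Gamma$ can be replaced by a quantifier over the reals $c$. So any relation defined from $G$ using quantifiers over $\bR$ and $\Gamma$ belongs to $\Delta^M$.

Let $d:\Gamma\to H$ be the natural $\OD^W$ surjection. It decodes a quotient structure with a distinguished point, and sends all other sets to $\emptyset$. Set $\pi=d\circ\rho$. The relations $\pi(c)=\pi(c')$ and $\pi(c)\in\pi(c')$ assert the existence of isomorphisms coded in $\Gamma$, so they belong to $\Delta^M$. Consequently $H$, $\rho$ and all sets definable over $(H,\in)$ belong to $\HH(\Delta^M)$.\fin
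\end{notation}

\section{Uniform semiscales}\label{sec:semi}

The goal of this section is to construct the sequence $X$ described in the introduction. We first define a large family of norms in $W$, and then average them in $M$.

\subsection{The norms}

We work in $W$. For infinite $\lambda<\theta$, let $I_\lambda$ be the set of all measures on finite powers of $\lambda$.

Each $I_\lambda$ is a surjective image of $\bR$. To see this, fix $A$ such that there is an $\OD_A$ surjection from $\bR$ onto $\wp(\lambda^{<\omega})$. By Kunen's theorem, the members of $I_\lambda$ pull back under this surjection to $\OD_A$ sets of reals. A function uniformizing $Q_A$ is not ordinal definable from $A$ and a real. So by Wadge's Lemma, all $\OD_A$ sets of reals are reducible to it.

A \emph{code} is an $I_\lambda$-code for some $\lambda<\theta$. A \emph{stem} is a restriction $t\rest n$, where $t$ is a code and $n\geq1$. We regard $\lambda$ as part of a code and of each of its stems. We then have that

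\medskip\noindent
(1) every stem is ordinal definable, and every $B\in\Gamma$ is $B_t$ for some code $t$.
\medskip

\noindent The first assertion is Kunen's theorem. For the second, take the measures of a homogeneous tree for the complement of $B$.

Let $\cS\subseteq H$ be the set of all homogeneous trees. If $s\in\cS$ is a homogeneous tree for $A$, we write $A_s=A$ and $Q_s=Q_A$. For each $s$ and $\lambda$, Lemma \ref{prop} gives an $\OD_s$ representation of
\[
\{(t,z):t\text{ is an $I_\lambda$-code and }\varphi(A_s,B_t,z)\}.
\]
Take the least one in the canonical wellorder of $\OD_s$, and denote its tests by $(T^{s,t,z},\nu^{s,t,z})$. By (1), $z\notin Q_s$ if and only if $T^{s,t,z}$ has an infinite branch for some code $t$. Since stems are ordinal definable, this exhibits $\bR\setminus Q_s$ as the projection of an $\OD_s$ tree on ordinals. Taking leftmost branches, we get that

\medskip\noindent
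(2) $\bR\setminus Q_s$ has a semiscale that is $\OD^W_s$.
\medskip

Suppose now that $z\in Q_s$, and fix $\lambda$. Consider the tree of all pairs $(t\rest n,a)$, where $t$ is an $I_\lambda$-code and $a\in T^{s,t,z}$ has length $n$. An infinite branch would give a code $t$ and a branch of $T^{s,t,z}$, so there is none. The nodes are wellorderable, so the tree has a rank function $r_z$. For a stem $b=t\rest n$ of an $I_\lambda$-code, we define
\[
N_b(s,z)=[a\mapsto r_z(b,a)]_{\nu^{s,t,z}_n}.
\]
This depends on $t$ only through $b$. By (1), the function $N_b$ is $\OD^W$.

\begin{lemma}\label{limit}
Suppose $s\in\cS$, $z_i\in Q_s$ for all $i$, and $z_i\to z$. Suppose $t$ is a code such that for each $n\ge1$, the sequence $(N_{t\rest n}(s,z_i):i<\omega)$ is eventually constant. Then $\varphi(A_s,B_t,z)$ fails.
\end{lemma}

\begin{proof}
Let $(T,\nu)=(T^{s,t,z},\nu^{s,t,z})$. Choose $i_1<i_2<\cdots$ such that for all $i\ge i_n$, we have $z_i\rest n=z\rest n$ and $N_{t\rest n}(s,z_i)=N_{t\rest n}(s,z_{i_n})$. For such $i$, the tests at $(t,z_i)$ and $(t,z)$ have the same $n$th level. For $a\in T$ of length $n$, put $f_n(a)=r_{z_{i_n}}(t\rest n,a)$. Then for $\nu_{n+1}$-almost every $a$,
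\[
f_{n+1}(a)<r_{z_{i_{n+1}}}(t\rest n,a\rest n)=f_n(a\rest n).
\]
These sets of measure one have no thread. So $(T,\nu)$ is not positive.
\end{proof}

\subsection{Averaging the norms}

\begin{definition}
A set $Z\subseteq H$ is \textbf{approximable} if for every countable $\tau\subseteq H$ there is an $\OD^W$ set $O\subseteq H$ such that $Z\cap\tau=O\cap\tau$.\fin
\end{definition}

\begin{theorem}[Uniform semiscales]\label{uniform}
Suppose $M\in\{M_0,M_1\}$ and $\Delta^M\ne\Gamma$. Then there is a sequence $X=(R_k:k<\omega)$ of approximable sets such that for every $s\in\cS$, the relations
\[
R^s_k=\{(z,z'):(s,z,z')\in R_k\}\qquad(k<\omega)
\]
form a semiscale on $Q_s$.
\end{theorem}

\begin{proof}
We work in $M$ and use Notation \ref{rho}. The words ``code'' and ``stem'', and the sets $I_\lambda$, keep the meanings they have in $W$.

For $\lambda<\theta$, the models $M$ and $W$ have the same subsets of $\lambda$, and hence the same $\omega$-sequences of such subsets. So $I_\lambda$ is a set of measures in $M$ as well, and the two models agree on the sets $B_t$. They also have the same $I_\lambda$-codes, because $I_\lambda$ is a surjective image of $\bR$ in $W$.

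\medskip\noindent\textit{Claim.} There are $\kappa<w(\Delta^M)$, an injection from the set of stems into $\kappa$, and a tree $\T$ such that for all reals $c$ and all codes $t$,
\[
B_t=\rho(c)\iff\exists f\in\kappa^\omega\ \forall n\ge1\ (c\rest n,t\rest n,f\rest n)\in\T.\tag{3}
\]

\noindent\textit{Proof of the Claim.} Fix a homogeneous tree $s_G$ for $G$. For each $\lambda<\theta$, apply Lemma \ref{prop} in $M$ to $s_G$, $I_\lambda$ and the formula $\forall r\,(r\in B_t\leftrightarrow(c,r)\in G)$. Choose the least representation that is ordinal definable from $s_G$ and $\Gamma$. The union over $\lambda$ of the trees of these representations satisfies (3) for some ordinal $\kappa$. By (1), we may take $\kappa$ so large that the stems inject into it.

The existence of such an ordinal, injection and tree is a $\Sigma_1$ statement, since the instances of (3) are witnessed by a set of branches and rank functions. Its parameters are $\bR$, $\rho$, the sets of codes and stems, and the map $t\mapsto B_t$. The last three are definable over $(H,\in)$, so all the parameters lie in $\HH(\Delta^M)$. By clause 6 of Theorem \ref{facts}, there are witnesses in $\HH(\Delta^M)$. For these witnesses, $\kappa<w(\Delta^M)$.\hfill$\square$

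\medskip
Using the injection and a pairing function, we regard $\T$ as a tree on $\omega\times\kappa$. Each node $q$ of length $n\ge1$ in a section $\T_c$ then determines a stem $b(q)$ of length $n$. By (1) and (3), $p[\T]=\bR$.

By clause 5 of Theorem \ref{facts}, some countable set $\sigma$ of measures witnesses that $\T$ is weakly homogeneous. Let $\sigma'$ be the set of those $m\in\sigma$ that concentrate on nodes of positive length in some $\T_c$. For $m\in\sigma'$, let $R_m$ be the set of triples $(s,z,z')$ such that $s\in\cS$, $z,z'\in Q_s$ and
\[
N_{b(q)}(s,z)\le N_{b(q)}(s,z')\tag{4}
\]
for $m$-almost every $q$. We show that any enumeration of $\{R_m:m\in\sigma'\}$ is as required.

First, $R_m$ is approximable. Let $\tau\subseteq H$ be countable. Then $\tau\in M$, since $\pi$ maps $\bR$ onto $H$. By countable completeness there is a single $q$ such that, for all triples in $\tau$ with $s\in\cS$ and $z,z'\in Q_s$, (4) holds at $q$ if and only if it holds $m$-almost everywhere. The set of all triples that satisfy (4) at this $q$ is $\OD^W$, and it agrees with $R_m$ on $\tau$.

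Next, fix $s\in\cS$. Each $R^s_m$ is a prewellordering of $Q_s$, because $m$ is a countably complete ultrafilter. Suppose $z_i\in Q_s$, $z_i\to z$, and for each $m\in\sigma'$ the $z_i$ are eventually $R^s_m$-equivalent to one another. We must show that $z\in Q_s$.

Let $B\in\Gamma$, say $B=\rho(c)$. Choose a positive test $(\T_c,(m_n:n<\omega))$ with all $m_n\in\sigma$. For each $n\ge1$, choose $i_n$ such that the $z_i$ with $i\ge i_n$ are $R^s_{m_n}$-equivalent. By countable completeness of $m_n$, the set
\[
Y_n=\{q\in\T_c:|q|=n\text{ and }N_{b(q)}(s,z_i)=N_{b(q)}(s,z_{i_n})\text{ for all }i\ge i_n\}
\]
belongs to $m_n$. Take a thread through the sets $Y_n$. It is a branch of $\T_c$. So by (3), the stems along it are the restrictions of a code $t$ with $B_t=B$. For every $n\geq 1$, the sequence $(N_{t\rest n}(s,z_i):i<\omega)$ is eventually constant. By Lemma \ref{limit}, $\varphi(A_s,B,z)$ fails. Since $B\in\Gamma$ was arbitrary, $z\in Q_s$.
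\end{proof}

\section{Approximable sets belong to both models}\label{sec:transfer}

In this section we show that the sequence just built in one model also belongs to the other. We begin with the determinacy of the games that we will use.

\begin{lemma}[Kechris--Woodin]\label{kw}
Suppose $M$ is a determinacy model and $(P_\xi:\xi<\eta)\in M$ is a sequence of sets of reals. Suppose $P\subseteq\bR$, and for every countable $\tau\subseteq\bR$ there is $\xi$ such that $P\cap\tau=P_\xi\cap\tau$. Then $P$ is determined.
\end{lemma}

\begin{proof}
Suppose not. Call a countable Turing ideal $\tau$ \emph{bad} for a game if every strategy in $\tau$, for either player, loses some play that belongs to $\tau$. By closing off, every real lies in an ideal that is bad for $P$, and hence for some $P_\xi$. For $r\in\bR$, let $\xi(r)$ be the least $\xi$ such that $r$ lies in an ideal that is bad for $P_\xi$. This function belongs to $M$, and $r\le_Tr'$ implies $\xi(r)\le\xi(r')$.

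Consider the game in which I builds reals $x$ and $a$, and II builds reals $y$ and $b$. Letting $r$ code the whole run, I wins if and only if $a\oplus b\in P_{\xi(r)}$. This game belongs to $M$, so one of the players has a winning strategy $\Sigma$. Let $\tau$ be an ideal that contains $\Sigma$ and is bad for $P_{\xi(\Sigma)}$. Then $\xi(r)=\xi(\Sigma)$ whenever $r\in\tau$ and $\Sigma\le_Tr$.

The same player can play the game $P_{\xi(\Sigma)}$ by following $\Sigma$ and pretending that the opponent's auxiliary real is $\Sigma$ itself. This strategy belongs to $\tau$. Every play in $\tau$ that follows it comes from a run $r\in\tau$ with $\Sigma\le_Tr$, so the strategy wins every such play. This contradicts the choice of $\tau$.
\end{proof}

\begin{theorem}\label{transfer}
Suppose $M\in\{M_0,M_1\}$ and $\Delta^M\ne\Gamma$. Then every $\omega$-sequence of approximable sets belongs to $M$.
\end{theorem}

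\begin{proof}
We use Notation \ref{rho}. For $x\in\bR$, set $c^x_n=g_x(\la n\ra^\frown x)$, and let $J_x\in\Gamma$ be the join of the sets $\rho(c^x_n)$ for $n<\omega$. By Lemma \ref{od}, the relation
\[
\{(x,y):y\subseteq\omega\text{ and }y\notin\OD^W_{J_x}\}
\]
is definable from $G$ using quantifiers over $\bR$ and $\Gamma$. So it belongs to $\Delta^M$. All its sections are nonempty. Let $F\in M$ uniformize it, and set
\[
C=\{\la n\ra^\frown x:n\in F(x)\}.
\]
We show that $\pi^{-1}[Z]$ is Wadge reducible to $C$ whenever $Z$ is approximable. This suffices, because $\pi,C\in M$ and countably many reductions can be coded by one real.

Fix an approximable $Z$. Consider the game in which I builds $a$, II builds $b$, and II wins if and only if
\[
\pi(a)\in Z\iff b\in C.
\]
Replacing $Z$ by the $\OD^W$ subsets of $H$ gives a family of games that is wellordered in $M$. On any countable set of plays, our game agrees with one of them. By Lemma \ref{kw}, it is determined. A winning strategy for II gives the desired reduction.

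Suppose instead that I has a winning strategy. Then there is $x$ such that for all $b$, we have $b\in C$ if and only if $\pi(g_x(b))\notin Z$. Let $O$ be an $\OD^W$ set that agrees with $Z$ on $\{\pi(c^x_n):n<\omega\}$. Then
\[
F(x)=\{n:d(\rho(c^x_n))\notin O\}.
\]
The set on the right is $\OD^W_{J_x}$. This contradicts the choice of $F$.
\end{proof}

\section{A proof of $\LSA$ from divergent models}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{easy}, we may assume that $\Delta^{M_0}\ne\Gamma$ and $\Delta^{M_1}\ne\Gamma$. Let $X$ be given by Theorem \ref{uniform} applied to $M_0$. By Theorem \ref{transfer}, $X\in M_0\cap M_1$.

Let $N$ be the least inner model of $\ZF$ that has $\Gamma$ and $X$ as elements. Then $N\subseteq M_0\cap M_1$. Therefore $N\models\AD^+$ and $\wp(\bR)\cap N=\Gamma$. In particular, $W$ is definable in $N$ as $L(\wp(\bR))$.

Working in $N$, let $K^+$ be the inner model of all sets that are hereditarily ordinal definable from $X$ and a real. Let $K$ be $L(\wp(\bR))$ as computed in $K^+$. Then $K$ is a determinacy model, and $K\subseteq W$. Thus $\Delta^K\subseteq\Gamma$. We verify the other two hypotheses of Lemma \ref{criterion}.

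First, $\Delta^K\ne\wp(\bR)\cap K$. The set $\{(x,y):y\notin\OD^N_{X,x}\}$ belongs to $K$, and all its sections are nonempty. A function $F\in K$ uniformizing it would be $\OD^N_{X,x}$ for some real $x$, and then $F(x)\in\OD^N_{X,x}$. So there is no such function, and the set is not Suslin in $K$.

Second, suppose $A\in\Delta^K$. In $K$, let $s$ be a homogeneous tree for $A$, on some $\lambda<\Theta^K$. By the Coding Lemma, $K$ and $W$ have the same subsets of $\lambda$. So $s$ is also a homogeneous tree for $A$ in $W$, that is, $s\in\cS$. By Theorem \ref{uniform}, $Q_A$ has a semiscale definable from $X$ and $s$. By (2) of Section \ref{sec:semi}, its complement has a semiscale that is $\OD^W_s$. Since $s\in K^+$, both semiscales are ordinal definable in $N$ from $X$ and a real. They are coded by sets of reals, so they belong to $K$. Hence $Q_A\in\Delta^K$.

By Lemma \ref{criterion}, $K\models\LSA$.
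\end{proof}

\begin{remark}
Suppose $\Delta^{M_0}\neq\Gamma$ and $\Delta^{M_1}\neq\Gamma$, and let $E\in\Gamma$. The proof is unchanged if $E$ is allowed as a parameter alongside $X$. So $E$ belongs to a model of $\LSA$ whose sets of reals form a subclass of $\Gamma$ that is closed under ordinal definability in $W$. This is the analogue, for the common part of divergent models, of the main theorem of \cite{KMS}.\fin
\end{remark}

\end{document}
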